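\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nil}{\operatorname{nil}}
\renewcommand{\mod}{\operatorname{mod}}
\newcommand{\la}{\Lambda}
\newcommand{\C}{\mathcal C}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\X}{\mathcal X}
\newcommand{\ii}{\mathbf i}
\newcommand{\one}{\mathbf 1}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Cluster structures for arbitrary Coxeter groups]{Cluster structures for arbitrary Coxeter groups and unipotent cells}
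\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Buan, Iyama, Reiten and Scott constructed 2-Calabi-Yau categories with a cluster structure from elements of Coxeter groups with labels $2$, $3$ and $\infty$. We extend this to all Coxeter groups of finite rank. The exchange matrices now have entries in the Grothendieck ring of a tensor category. We deduce that the exchange matrices attached to a real Cartan matrix are all totally sign-skew-symmetric and sign-coherent exactly when each product $a_{ij}a_{ji}$ is of the form $4\cos^2(\pi/m)$ or is at least $4$. As an application, the unipotent cells of every Kac-Moody group, symmetrizable or not, have cluster algebras as coordinate rings, with positive Laurent expansions.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $\la$ be the preprojective algebra of a finite graph without loops. To each element $w$ of the Coxeter group of the graph, Buan, Iyama, Reiten and Scott \cite{birs} attached a stably 2-Calabi-Yau (2-CY) category $\Sub\la/I_w$. Each reduced expression of $w$ gives a cluster tilting object with $l(w)$ summands and an explicit quiver, and the exchange of summands follows the mutation rule of Fomin and Zelevinsky \cite{fz}. They conjectured that this category models a cluster algebra structure on the unipotent cell $U^w$, and this was proved by Geiss, Leclerc and Schr\"oer \cite{gls3}. The Coxeter groups which occur have all labels $m_{ij}$ in $\{2,3,\infty\}$, and the Kac-Moody groups are of symmetric type.

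These restrictions have been weakened in several ways. Demonet \cite{de} used actions of finite groups to pass to symmetrizable types. Cluster structures on unipotent cells and related varieties are known for all symmetrizable Kac-Moody groups \cite{gy,sw,by}. Duffield and Tumarkin \cite{dt1,dt2} categorified mutation for the finite non-crystallographic cluster types $H_3$, $H_4$ and $I_2(m)$, and Qiu and Zhang \cite{qz} recast this using fusion categories. Quivers and preprojective algebras in fusion categories were attached to all Coxeter groups by Heng \cite{he} and by Heng and Licata \cite{hl}. Without symmetrizability it is not even clear that mutation preserves sign-skew-symmetry, which is needed to define a cluster algebra. For acyclic integer matrices this was conjectured in \cite{bfz} and proved by Huang and Li \cite{huli}, using infinite unfoldings. The matrices attached to reduced expressions are in general not acyclic.

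The purpose of this paper is to remove the restrictions. For every element $w$ of every Coxeter group of finite rank we obtain a stably 2-CY category $\C_w$ with an action of a tensor category. Each reduced expression gives a cluster tilting subcategory with $l(w)$ free orbits. The orbits can be exchanged indefinitely, and each exchange follows the Fomin-Zelevinsky rule over the Grothendieck ring (Theorem \ref{main}).

One category serves all reflection representations of the group at once. This gives total sign-skew-symmetry and sign-coherence for the real exchange matrices attached to words, for exactly the Cartan matrices where these properties can hold (Theorem \ref{real}). In particular we determine which acyclic real matrices have them. For an arbitrary generalized Cartan matrix we then show that $\mathbb C[U^w]$ is a cluster algebra, that it equals its upper cluster algebra, and that Laurent expansions are positive (Theorem \ref{cell}).

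The categories themselves are obtained from \cite{birs} by unfolding. The main point is that no loops or 2-cycles ever appear between orbits. We prove this with a version of Lenzing's trace argument \cite{le}, twisted by a functor which need not be invertible. We do not settle the conjecture of \cite{birs} that the cluster tilting graph is connected.

Section \ref{s1} treats coloured graphs and contains the trace argument. Section \ref{s2} contains the main theorem, and Section \ref{s3} deals with Kac-Moody groups. We work over $\mathbb C$ and compose maps from right to left. References to \cite{birs} number its three chapters 1, 2 and 3.

\section{2-CY categories for coloured graphs}\label{s1}

We first fix the exchange matrices to be studied. We then carry the construction of \cite{birs} over to certain infinite graphs, and investigate loops, 2-cycles and mutation there.

\subsection{Exchange matrices}
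Let $S$ be a finite set. A \emph{real Cartan matrix} is a real matrix $A=(a_{ij})_{i,j\in S}$ with $a_{ii}=2$, with $a_{ij}\le0$ for $i\ne j$, and with $a_{ij}=0$ if and only if $a_{ji}=0$. It is of \emph{Coxeter type} if for all $i\neq j$ the product $a_{ij}a_{ji}$ lies in
$$\mathbb J=\{4\cos^2(\pi/m)\mid m=2,3,\dots\}\cup[4,\infty).$$
We then put $m_{ij}=m$ if the product is $4\cos^2(\pi/m)$ and $m_{ij}=\infty$ otherwise, and denote by $W$ the corresponding Coxeter group. Every Coxeter group of finite rank arises in this way, and every generalized Cartan matrix is of Coxeter type. The group $W$ acts on $\mathbb R^S$ by $s_i\alpha_j=\alpha_j-a_{ij}\alpha_i$. The coordinates of $u(\alpha_j)$ are all nonnegative if $l(us_j)>l(u)$, and all nonpositive otherwise \cite[4.1, 4.2]{bb}.

Let $\ii=(i_1,\dots,i_\ell)$ be a word in $S$. For a position $k$, let $k^+$ and $k^-$ be the next and the previous position carrying the letter $i_k$. Let $p(k,j)$ be the last position $\le k$ carrying the letter $j$. We call $k$ \emph{exchangeable} if $k^+$ exists, and \emph{frozen} otherwise. The matrix $B_A(\ii)$ has $\ell$ rows, and for each exchangeable $k$ it has the column
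\begin{equation}\label{B}
v_{k^+}-v_{k^-}+\sum_{j\ne i_k}a_{ji_k}\bigl(v_{p(k^+,j)}-v_{p(k,j)}\bigr).
\end{equation}
Here $v_1,\dots,v_\ell$ is the standard basis. Throughout, terms whose index does not exist are omitted.

Write $[b]_+=\max(b,0)$. \emph{Mutation} at an exchangeable index $k$ changes the signs in row and column $k$, and replaces the other entries by
\begin{equation}\label{FZ}
b'_{pq}=b_{pq}+b_{pk}[b_{kq}]_++[-b_{pk}]_+b_{kq}.
\end{equation}
A matrix is \emph{sign-skew-symmetric} if $b_{pq}$ and $-b_{qp}$ have the same sign ($+$, $-$ or $0$) for all exchangeable $p,q$. It is \emph{totally} sign-skew-symmetric if this holds throughout its mutation class. We call it \emph{sign-coherent} if the following holds for each matrix in its mutation class: when an identity matrix is appended below it and any sequence of mutations is applied, each column of the appended part is nonnegative or nonpositive.

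\subsection{Unfoldings}
Let $A$ be of Coxeter type. Let $\Gamma$ be a locally finite graph, with $n_{xy}$ edges between the vertices $x$ and $y$. Let $c\colon\Gamma_0\to S$ be a surjective colouring in which adjacent vertices have different colours. We call $\Gamma$ an \emph{unfolding} of $A$ if there is a function $d\colon\Gamma_0\to\mathbb R_{>0}$ with
\begin{equation}\label{unf}
\sum_{c(x)=i}d(x)n_{xy}=-a_{ij}d(y)\qquad\text{whenever }c(y)=j\ne i.
\end{equation}

Fix an unfolding, an element $w\in W$ and a reduced word $\ii$ for $w$. Order the set of pairs $(k,x)$ with $c(x)=i_k$ by the relation generated by $(k,x)<(l,y)$ when $k<l$ and $x,y$ are equal or adjacent. Each pair has finitely many predecessors. For a finite lower set $D$, let $w_D$ be the product of the reflections $s_x$, for $(k,x)\in D$, in order of increasing $k$. It lies in the Coxeter group of $\Gamma$. The following folding argument goes back to Lusztig \cite{lu}.

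\begin{lemma}\label{reduced}
The expression defining $w_D$ is reduced. If $\ii'$ is another reduced word for $w$, then $w_D$ is a prefix of one of the elements $w'_{D'}$ attached to $\ii'$.
\end{lemma}

\begin{proof}
The product $\sigma_i$ of the commuting reflections $s_x$ with $c(x)=i$ acts on $\bigoplus_x\mathbb Z\alpha_x$ and permutes the real roots. Put $\pi(\alpha_x)=d(x)\alpha_{c(x)}$. Then $\pi\sigma_i=s_i\pi$ by \eqref{unf}. Every real root is positive or negative, and $\pi$ preserves this sign. Hence $\beta_{k,x}=\sigma_{i_1}\cdots\sigma_{i_{k-1}}\alpha_x$ is positive. Only reflections indexed by predecessors of $(k,x)$ act nontrivially in this formula. So the expression for $w_D$ is reduced, with inversion set $\{\beta_{k,x}\mid(k,x)\in D\}$.

The $\beta_{k,x}$ are exactly the positive real roots $\beta$ with $w^{-1}\pi(\beta)<0$. Indeed, they have this property. Conversely, apply $\sigma_{i_1},\sigma_{i_2},\dots$ to such a $\beta$. Just before its sign first changes, the root is supported on one colour, and so it is simple. Thus the set of all $\beta_{k,x}$ depends only on $w$. The last assertion follows, since inclusion of inversion sets is the prefix order \cite[3.1.3]{bb}.
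\end{proof}

Let $\la$ be the preprojective algebra of $\Gamma$, and $\nil\la$ the category of finite dimensional nilpotent $\la$-modules. For $i\in S$, let $I_i$ be the ideal generated by the idempotents $e_x$ with $c(x)\ne i$. For $c(x)=i_k$ put
$$X_{k,x}=\la e_x/I_{i_1}\cdots I_{i_k}e_x.$$
This module has Loewy length at most $k$, so it is supported within distance $\ell$ of $x$. Let $\T_{\ii}=\add\{X_{k,x}\}$, and let $\C_w=\Sub\T_{\ii}$ be the category of submodules of its objects. A subcategory is \emph{locally finite} if each vertex lies in the support of only finitely many of its indecomposable objects. Such a subcategory is functorially finite.

\begin{proposition}\label{cat}
\begin{itemize}
\item[(a)] The category $\C_w$ depends only on $w$ and $\Gamma$. It is closed under submodules and extensions, and is an exact stably 2-CY category.
\item[(b)] $\T_{\ii}$ is a locally finite cluster tilting subcategory of $\C_w$. The $X_{k,x}$ are indecomposable and pairwise non-isomorphic, and $X_{k,x}$ is projective if and only if $k$ is frozen.
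\item[(c)] Let $q$ be exchangeable. The matrix counting arrows $X_{p,x}\to X_{q,y}$ minus arrows $X_{q,y}\to X_{p,x}$ is obtained from the $(p,q)$ entry of \eqref{B} on replacing $1$ by $(\delta_{xy})$ and $-a_{i_pi_q}$ by $(n_{xy})$.
\end{itemize}
\end{proposition}

\begin{proof}
We use the following from \cite[2.1.11, 2.2.3, 2.2.8, 2.4.1]{birs}. Let $u=s_{x_1}\cdots s_{x_r}$ be a reduced expression for a finite graph, and put $I_x=\la(1-e_x)\la$. Then $\Sub\la/I_u$ is extension closed and stably 2-CY. The modules $\la e_{x_p}/I_{x_1}\cdots I_{x_p}e_{x_p}$ are the distinct indecomposable summands of a cluster tilting object, and the projective ones are those with $p$ frozen. The quiver is given by \eqref{B} for the symmetric Cartan matrix of the graph. Vertices not occurring in $u$ can be added or deleted without changing $\la/I_u$, so this applies to $u=w_D$.

The summands obtained for $w_D$ are the $X_{k,x}$ with $(k,x)\in D$. To see this, note that the top of a proper submodule $N$ of $\la e_x$ is supported on vertices in or adjacent to the support of $\la e_x/N$. So in forming $I_{i_1}\cdots I_{i_k}e_x$ from right to left, only $(k,x)$ and its predecessors have any effect. Thus $\C_w$ is the directed union of the categories $\C_D=\Sub\la/I_{w_D}$. It is closed under submodules and extensions, and it is independent of $\ii$ by Lemma \ref{reduced}.

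Let $Z\in\C_w$. Choose $D$ so that $Z\in\C_D$ and $D$ contains all $(k,x)$ with $x$ within distance $\ell$ of the support of $Z$. Then $D$ indexes all indecomposables of $\T_{\ii}$ having a nonzero map to or from $Z$. Those which are projective in $\C_D$ have $k$ frozen, and remain projective and injective when $D$ grows. So the projective cover and injective envelope of $Z$ in $\C_D$ also serve in $\C_w$, and $\C_w$ is Frobenius. The duality $\Ext^1(Y,Z)\simeq\Ext^1(Z,Y)^*$ is given by a trace form \cite[Section 8]{gls2}, and hence is functorial on all of $\nil\la$. The assertions (b) and (c) can be checked in $\C_D$ for large $D$.
\end{proof}

\subsection{Loops and 2-cycles}
Let $\T$ be any locally finite cluster tilting subcategory of $\C_w$. Let $\mod\T$ be the category of contravariant functors of finite length on $\T$. It contains $(-,Z)=\Hom(-,Z)|_{\T}$ for every $Z\in\C_w$. By \cite[1.1.7]{birs} there is an exact sequence
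\begin{equation}\label{res}
0\to T_1\to T_0\to Z\to0\qquad(T_0,T_1\in\T),
\end{equation}
and it gives a projective resolution of $(-,Z)$. Since $\C_w$ is closed under kernels, $\mod\T$ has global dimension at most $3$.

A non-projective indecomposable $X\in\T$ has exchange sequences
$$0\to X^*\to B_X\to X\to0,\qquad 0\to X\to B'_X\to X^*\to0,$$
given by minimal approximations by the remaining indecomposables \cite[5.3]{iy}. If there is no loop at $X$, the simple functor $S_X$ has the minimal resolution
\begin{equation}\label{simple}
0\to(-,X)\to(-,B'_X)\to(-,B_X)\to(-,X)\to S_X\to0.
\end{equation}

Suppose that the indecomposables of $\T$ are partitioned into \emph{classes}, none of which contains both a projective and a non-projective object. A \emph{symmetry} is a linear functor $\Phi\colon\T\to\T$ with a left adjoint $\Psi$, such that both preserve the radical and $\Phi$ preserves the additive closure of each class. Put $\gr^n=\rad^n/\rad^{n+1}$ and
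$$K^n=\bigoplus_Z\gr^n(Z,\Phi Z),$$
where $Z$ runs over the indecomposables up to isomorphism. Consider the two maps
$$\bigoplus_{Z,Y}\gr^n(Z,Y)\otimes\gr^0(Y,\Phi Z)\longrightarrow K^n,\qquad u\otimes v\mapsto vu,\quad u\otimes v\mapsto\Phi(u)v.$$
The first is bijective. So is the second, since the adjunction preserves the powers of the radical and turns it into the composition of $\gr^0(\Psi Y,Z)$ with $\gr^n(Z,Y)$. We therefore have an automorphism
$$\gamma\colon K^n\to K^n,\qquad\gamma(vu)=\Phi(u)v.$$
It maps the summand at $Z$ into the summands at the direct summands of $\Phi Z$.

The next result is the key step. For $\Phi$ the identity, the method is that of \cite{le,ig,gls1}.

\begin{proposition}\label{trace}
Let $\Phi$ be a symmetry. Let $n=1$, or let $n=2$ and assume that there are no arrows inside any class. Then we have the following.
\begin{itemize}
\item[(a)] $\gr^n(Z,\Phi Z)\neq0$ whenever the quiver of $\T$ has a path of length $n$ from $Z$ to a direct summand of $\Phi Z$.
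\item[(b)] The map $1-\gamma\colon K^n\to K^n$ is surjective.
\end{itemize}
\end{proposition}

\begin{proof}
(a) This is clear for $n=1$. For $n=2$ we show that the surjective composition map
$$\alpha\colon\bigoplus_{Z,Y}\gr^1(Z,Y)\otimes\gr^1(Y,\Phi Z)\to K^2$$
is injective. Let $Z'$ be in the class of $Z$, and let $P_2\to P_1\xrightarrow{b}Z'$ give the beginning of the minimal resolution of $S_{Z'}$.

We claim that $Z$ is not a summand of $P_2$. If $Z'$ is not projective, this follows from \eqref{simple}, as there is no arrow $Z'\to Z$. If $Z'$ is projective, then $b$ is not surjective. Hence $P_1\to\operatorname{Im}b$ is a minimal right $\T$-approximation in $\C_w$. Its kernel lies in $\T$, so it equals $P_2$, and by minimality it has no injective summand. This proves the claim.

Now let $u\colon Z\to P_1$ be radical with $bu\in\rad^3$. After changing $u$ by an element of $\rad^2$, we have $bu=0$. Then $u$ factors through $P_2$, and the claim gives $u\in\rad^2$. So $\alpha$ is injective.

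(b) Let $H=\bigoplus_Z\Hom(Z,\Phi Z)$. Let $C\subseteq H$ be spanned by the elements $[u,v]=vu-\Phi(u)v$, where $u\colon Z\to Y$ and $v\colon Y\to\Phi Z$, with $Z,Y$ indecomposable. We first show that $C$ contains every radical map $f\colon Z\to\Phi Z$.

For $T\in\T$, define the trace of a map $T\to\Phi T$ to be the sum of its diagonal components in $H/C$. Then $\tr(vu)=\tr(\Phi(u)v)$. Extend $\Phi$ to $\mod\T$ by $\Phi M=M\circ\Psi$. This functor is exact and sends $(-,T)$ to $(-,\Phi T)$. A map $h\colon M\to\Phi M$ therefore lifts to a map $h_\bullet\colon P_\bullet\to\Phi P_\bullet$ of finite projective resolutions, and we put $\tr h=\sum_r(-1)^r\tr h_r$. For a null-homotopic map this sum telescopes to zero, so $\tr h$ is independent of the choices. By the horseshoe lemma it is additive on short exact sequences compatible with $h$.

Take $M=(-,Z)$, and let $M_r$ be the kernel of $\Phi^{r-1}(f)\cdots\Phi(f)f\colon M\to\Phi^rM$, with $M_0=0$. Since $\rad^r(Z,-)=0$ for large $r$, the $M_r$ form a finite filtration of $M$. By exactness $f(M_r)\subseteq\Phi M_{r-1}$. So $f$ induces zero on each factor, and $\tr f=0$. That is, $f\in C$.

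As $[1,v]=0$, the space $C$ is spanned by the $[u,v]$ with $u$ radical. Modulo $\rad^2$ such an element is $(1-\gamma)(vu)$. This proves (b) for $n=1$.

Let $n=2$. The identity
$$[u_2u_1,v]=[u_1,vu_2]+[u_2,\Phi(u_1)v]$$
shows that $C$ is spanned by the $[u,v]$ with $u$ irreducible. Then $Z$ and $Y$ lie in different classes, so $v$ is radical. As $\alpha$ is bijective, we can define $\rho\colon K^2\to K^2$ by $\rho(\alpha(u\otimes v))=\Phi(u)v$. By the above, $1-\rho$ is surjective. Also $\rho^2=\gamma$, as one sees on an element $vu_2u_1$ with $v\in\gr^0$.

Use $\alpha$ to write $K^2=\bigoplus_{p\ne q}K_{pq}$, where $p$ is the class of $Z$ and $q$ that of $Y$. Then $\rho K_{pq}\subseteq K_{qp}$. If $x\in K_{pq}$ equals $(1-\rho)y$, then $y_{qp}=\rho y_{pq}$, and hence $x=(1-\gamma)y_{pq}$.
\end{proof}

\begin{corollary}\label{ordinary}
The quiver of $\T$ has no loops or 2-cycles.
\end{corollary}

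\begin{proof}
Take classes with one element and let $\Phi$ be the identity. Then $\gamma=1$, so we get first $K^1=0$ and then $K^2=0$.
\end{proof}

\subsection{Mutation}
We now exchange infinitely many objects at once. The arguments are adapted from \cite{gls1,pa,dk}.

For indecomposables $Y,Z\in\T$ with $Z$ non-projective, let $\tilde b_{YZ}$ be the number of arrows $Y\to Z$ minus the number of arrows $Z\to Y$. Since the global dimension is finite, we identify the split Grothendieck group $K_0(\T)$ with $K_0(\mod\T)$. It has the bilinear form $\langle[T],[M]\rangle=\dim M(T)$, and an element $\xi$ is determined by the function $\langle-,\xi\rangle$.

The \emph{index} of $Z\in\C_w$ is $\ind_{\T}Z=[(-,Z)]=[T_0]-[T_1]$, with the notation of \eqref{res}. If $\Ext^1(Z,Z')=0$, then applying $\Hom(-,Z')$ to \eqref{res} gives
$$\langle\ind_{\T}Z,\ind_{\T}Z'\rangle=\dim\Hom(Z,Z').$$
So for another locally finite cluster tilting subcategory $\T'$, the map $\ind_{\T}\colon K_0(\T')\to K_0(\T)$ preserves the forms. In particular it is injective.

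\begin{proposition}\label{mut}
Let $\X$ be a set of non-projective indecomposables of $\T$ with no arrows between them.
\begin{itemize}
\item[(a)] Replacing each $X\in\X$ by $X^*$ gives a locally finite cluster tilting subcategory $\T^*$. The rows and columns of $(\tilde b_{YZ})$ indexed by $\X$ change sign, and the other entries become
\begin{equation}\label{block}
\tilde b_{YZ}+\sum_{X\in\X}\bigl(\tilde b_{YX}[\tilde b_{XZ}]_++[-\tilde b_{YX}]_+\tilde b_{XZ}\bigr).
\end{equation}
\item[(b)] Let $N\in\C_w$ have a resolution \eqref{res} in which $T_0$ or $T_1$ has no summand in $\X$. Then the coefficients of the non-projective objects in $-\ind_{\T}N$ transform by the same rule, as an additional row.
\end{itemize}
\end{proposition}

\begin{proof}
(a) The objects $B_X$ and $B'_X$ have no summands in $\X$. So $\T^*$ is the mutation of $\T$ with respect to the functorially finite subcategory $\add(\T\setminus\X)$, and is cluster tilting by \cite[5.1]{iy}. The $X^*$ are pairwise non-isomorphic since $\Ext^1(-,X^*)|_{\T}=S_X$. Local finiteness follows from $X^*\subseteq B_X$.

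Put $\beta_Z=[B_Z]-[B'_Z]=\sum_Y\tilde b_{YZ}[Y]$. By \eqref{simple} we have $\langle[Y],\beta_Z\rangle=-\delta_{YZ}$. Define $\beta^*_Z$ in the same way for $\T^*$. The map $\ind_{\T}\colon K_0(\T^*)\to K_0(\T)$ sends $[X^*]$ to $[B'_X]-[X]$ and fixes the other basis elements, so it is bijective. Pairing with the images of the basis elements gives
$$\ind_{\T}\beta^*_{X^*}=-\beta_X,\qquad\ind_{\T}\beta^*_Z=\beta_Z+\sum_{X\in\X}[\tilde b_{XZ}]_+\beta_X\quad(Z\notin\X).$$
Now apply the inverse map, which sends $[X]$ to $[B'_X]-[X^*]$.

(b) If $T_1$ has no summand in $\X$, then \eqref{res} stays exact under $\Hom(\T^*,-)$. So $\ind_{\T^*}N$ is obtained by substituting $[B_X]-[X^*]$ for $[X]$. If $T_0$ has none, push \eqref{res} out along the maps $X\to B'_X$ for the summands $X\in\X$ of $T_1$. The new middle term is the direct sum of $T_0$ and the corresponding $X^*$, since $\Ext^1(X^*,T_0)=0$. So we substitute $[B'_X]-[X^*]$ for $[X]$. These are the two cases of \eqref{block} for a row which is nonpositive, respectively nonnegative, on $\X$.
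\end{proof}

We call a partition \emph{admissible} if there are no arrows inside a class and all arrows between two given classes point the same way. Each block of $(\tilde b_{YZ})$ is then nonnegative or nonpositive. If $\X$ is a class, then \eqref{block} is the rule \eqref{FZ} applied to the blocks.

\section{Cluster structures for arbitrary Coxeter groups}\label{s2}

In this section $(W,S)$ is any Coxeter system with $S$ finite. We construct a single graph which unfolds all its Cartan matrices and has enough symmetries for Proposition \ref{trace} to apply.

\subsection{Preprojective algebras in tensor categories}
We use a graded variant of the construction in \cite{he,hl}. The grading accounts for non-symmetric Cartan matrices, and it is also used in excluding loops and 2-cycles.

For $3\le m<\infty$ there is a spherical fusion category, the Temperley-Lieb-Jones category, with self-dual simple objects $J_0,\dots,J_{m-2}$ and
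$$J_a\otimes J_b=\bigoplus_cJ_c,\qquad|a-b|\le c\le\min(a+b,\,2m-4-a-b),\quad c\equiv a+b\pmod 2.$$
The map $J_a\mapsto\sin((a+1)\pi/m)/\sin(\pi/m)$ is a character of its Grothendieck ring (see \cite[3.3]{bk}).

Orient the Coxeter graph. To an edge $e\colon i\to j$ with label $m$ we attach a category $\V_e$ and an object $E_e$.
\begin{itemize}
\item[-] If $m<\infty$, write $t^nJ_a$ for the $\mathbb Z$-graded object $J_a$ placed in degree $n$. Let $\V_e$ consist of the finite direct sums of the $t^nJ_a$ with $n\equiv a\pmod2$, and let $E_e=tJ_1$.
\item[-] If $m=\infty$, let $\V_e$ be the category of finite dimensional $\mathbb Z^2$-graded vector spaces. Let $E_e$ be the sum of two lines, of degrees $(1,0)$ and $(0,1)$.
\end{itemize}
Let $\V$ be the Deligne product of the $\V_e$. It is a semisimple spherical category, and its simple objects have nonzero categorical dimension. Each simple object has a degree in a free abelian group. The ring $R=K_0(\V)$ is commutative, and we denote by $R_+$ the set of classes of objects. Put $E_{ij}=E_e$ and $E_{ji}=E_e^*$, and put $E_{ij}=0$ if $m_{ij}=2$. We write $[V:L]$ for the multiplicity of a simple object $L$ in $V$.

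\begin{lemma}\label{even}
If $F\in\V$ is simple of degree $0$, then $[L\otimes F:L]>0$ for some simple $L$.
\end{lemma}

\begin{proof}
It is enough to consider a factor $\V_e$ with $m<\infty$. There $F=J_{2b}$ with $2b\le m-2$, and we can take $L=t^bJ_b$.
\end{proof}

Let $\Gamma$ have the vertices $(i,L)$, with $i\in S$ and $L$ simple, where $(i,L)$ has colour $i$. Join $(i,L')$ and $(j,L)$ by $[L\otimes E_{ij}:L']$ edges for $i\neq j$.

\begin{lemma}\label{action}
\begin{itemize}
\item[(a)] Let $A$ be of Coxeter type with Coxeter system $(W,S)$. There is a ring homomorphism $d\colon R\to\mathbb R$, positive on simple objects, with $d(E_{ij})=-a_{ij}$. In particular $\Gamma$ is an unfolding of $A$.
\item[(b)] The category $\V$ acts on $\nil\la$ by exact functors, which preserve the modules supported on any given colour.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For $m<\infty$, send $t^nJ_a$ to $(a_{ij}/a_{ji})^{n/2}$ times the above character of $J_a$. For $m=\infty$, send the two lines to positive numbers $u,v$ with $u+v=-a_{ij}$ and $u^{-1}+v^{-1}=-a_{ji}$. These exist since $a_{ij}a_{ji}\ge4$. Then $d(i,L)=d(L)$ satisfies \eqref{unf}.

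(b) Consider families $(M_i)_{i\in S}$ in $\V$, with maps $f_e\colon M_i\to M_j\otimes E_e$ and $g_e\colon M_j\otimes E_e\to M_i$ for $e\colon i\to j$, such that for each $i$
$$\sum_{e\colon i\to j}g_ef_e-\sum_{e\colon j\to i}\tr_{E_e}(f_eg_e)=0.$$
Here $\tr_{E_e}$ is the right partial trace. Tensoring on the left gives an exact action of $\V$ on these families. We identify them with the finite dimensional $\la$-modules.

Write $M_i=\bigoplus_LM_{(i,L)}\otimes L$. Choose decompositions of the objects $L\otimes E_e$ into simples, with inclusions $\iota_h\colon L'\to L\otimes E_e$ and projections $p_h$. The indices $h$ are the edges of $\Gamma$, oriented from $(i,L')$ to $(j,L)$. Write
$$f_e=\sum_hf_h\otimes\iota_h,\qquad g_e=\sum_h(\dim L')^{-1}g_h\otimes p_h,$$
with linear maps $f_h$ and $g_h$. Taking full traces shows that $\tr_{E_e}(\iota_hp_{h'})$ is $\delta_{hh'}\dim L'/\dim L$ times the identity of $L$. So the component of the relation at a vertex $(i,L)$, multiplied by $\dim L$, is the preprojective relation $\sum g_hf_h-\sum f_hg_h=0$.

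The action preserves the families concentrated at one $i$. By exactness it therefore preserves nilpotent modules.
\end{proof}

\subsection{Cluster tilting subcategories}
Let $\C_w$ be the category attached to this graph. The functor $V\otimes-$ has $V^*\otimes-$ as adjoint on both sides. We call a cluster tilting subcategory $\T$ of $\C_w$ \emph{free} on $X_1,\dots,X_r$ if the objects $L\otimes X_k$, with $L$ simple, are pairwise non-isomorphic and are exactly the indecomposables of $\T$. For fixed $k$ they form an \emph{orbit}.

A free subcategory is locally finite, since for given $L'$ and $V$ only finitely many $L$ satisfy $[L\otimes V:L']>0$. By adjunction, either all or none of the objects in an orbit are projective. We use the orbits as classes.

\begin{lemma}\label{free}
Let $\T$ be free on $X_1,\dots,X_r$, and let $L$ be simple. Then $L\otimes-$ is a symmetry of $\T$, and it sends the minimal resolution of $S_{X_k}$ to that of $S_{L\otimes X_k}$.
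\end{lemma}

\begin{proof}
The functor $S_{X_k}(L^*\otimes-)$ has dimension $\delta_{jk}[L^*\otimes L':\one]$ at $L'\otimes X_j$. So it is the simple functor $S_{L\otimes X_k}$. A map is radical if and only if all simple functors vanish on it. Hence $f$ is radical if and only if $S_{X_k}(V\otimes f)=0$ for all $k$ and all $V\in\V$. This condition is preserved by tensoring, so $L\otimes-$ is a symmetry. Its extension to $\mod\T$ is exact and preserves projectives and radical maps between them. It therefore preserves minimal resolutions.
\end{proof}

Write the minimal right almost split map to $X_q$ in $\T$ as $\bigoplus_pF_{pq}\otimes X_p\to X_q$, with $F_{pq}\in\V$. By Lemma \ref{free} there are exactly $[L\otimes F_{pq}:L']$ arrows $L'\otimes X_p\to L\otimes X_q$. The \emph{exchange matrix} $B(\T)$ has the entries
$$b_{pq}=[F_{pq}]-[F_{qp}^*]\in R\qquad(X_q\text{ non-projective}).$$
The $(p,q)$ block of $(\tilde b_{YZ})$ is the matrix of multiplication by $b_{pq}$ on $R$. We put $[b]_+=b$ for $b\in R_+$ and $[b]_+=0$ for $b\in-R_+$.

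We can now prove the main result.

\begin{theorem}\label{main}
Let $(W,S)$ be any Coxeter system with $S$ finite, and let $w\in W$.
\begin{itemize}
\item[(a)] $\C_w$ is a $\Hom$-finite exact stably 2-CY category on which $\V$ acts.
\item[(b)] For each reduced word $\ii$ for $w$, the cluster tilting subcategory $\T_{\ii}$ is free, and $B(\T_{\ii})$ is given by \eqref{B} with $a_{ij}=-[E_{ij}]$. Every free cluster tilting subcategory has $l(w)$ orbits.
\item[(c)] For every free cluster tilting subcategory $\T$, there are no loops or 2-cycles between orbits, that is, the partition into orbits is admissible. In particular the entries of $B(\T)$ lie in $R_+\cup-R_+$.
\item[(d)] Exchanging a non-projective orbit $k$ of such a $\T$ gives a free cluster tilting subcategory $\T^*$, and $B(\T^*)$ is the mutation of $B(\T)$ at $k$.
\end{itemize}
\end{theorem}

\begin{proof}
(a), (b) Let $\mathcal N_k$ be the category of modules in $\nil\la$ annihilated by $I_{i_1}\cdots I_{i_k}$. These are the modules with an ascending filtration whose $p$th factor is supported on the colour $i_p$, for $p=1,\dots,k$. So $\V$ preserves $\mathcal N_k$. The module $X_{k,x}$ represents the functor $M\mapsto M_x$ on $\mathcal N_k$. Put $X_k=X_{k,(i_k,\one)}$. For $M\in\mathcal N_k$ we have
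$$\Hom(L\otimes X_k,M)\simeq\Hom(X_k,L^*\otimes M)\simeq\Hom_{\V}(\one,L^*\otimes M_{i_k})\simeq M_{(i_k,L)}.$$
Hence $L\otimes X_k\simeq X_{k,(i_k,L)}$. So $\V$ preserves $\T_{\ii}$ and $\C_w$, and Proposition \ref{cat} gives (a) and the first part of (b).

If $\T$ is free with $r$ orbits, then $K_0(\T)\simeq R^r$. The index gives injective maps $R^r\to R^{l(w)}$ and $R^{l(w)}\to R^r$. They are $R$-linear, as we see by tensoring \eqref{res}. Since $R$ is commutative, $r=l(w)$.

(c) We first exclude $F_{pp}\ne0$, where we put $n=1$. Having done this, we exclude $F_{qp}\otimes F_{pq}\ne0$, where we put $n=2$. In either case suppose that the object has a simple summand $F$. Then there is a path of length $n$ from $L'\otimes X_p$ to $L\otimes X_p$ whenever $[L\otimes F:L']>0$.

If $F$ has degree $0$, we can take $L'=L$ by Lemma \ref{even}. This contradicts Corollary \ref{ordinary}.

If $F$ has nonzero degree, let $\Phi=F^*\otimes-$ and $Z=F\otimes X_p$. There is a path of length $n$ from $Z$ to the summand $X_p$ of $\Phi Z$. So $K^n\ne0$ by Proposition \ref{trace}(a). Grade $K^n$ by giving the summand at $L\otimes X_k$ the degree of $L$. Then $\gamma$ is injective and homogeneous of degree $-\deg F\ne0$. Order the free abelian group of degrees. The lowest and highest components of a nonzero $y\in K^n$ show that $(1-\gamma)y$ has at least two nonzero components. So no nonzero homogeneous element is in the image of $1-\gamma$. This contradicts Proposition \ref{trace}(b).

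(d) By (c), Proposition \ref{mut} applies to the orbit $k$. By Lemma \ref{free}, the map $L\otimes B_{X_k}\to L\otimes X_k$ is minimal right almost split in $\T$. Taking kernels, we get $(L\otimes X_k)^*\simeq L\otimes X_k^*$. So $\T^*$ is free, and \eqref{block} is the rule \eqref{FZ} in $R$.
\end{proof}

\noindent\textbf{Example.}
For $W$ of type $H_4$, each connected component of $\Gamma$ is of type $E_8$. For the longest element $w_0$, the category $\C_{w_0}$ is a direct sum of copies of the module category of the preprojective algebra of type $E_8$. A free cluster tilting subcategory has $60$ orbits, of which $56$ can be exchanged.

\subsection{Real exchange matrices}
We now specialize from $R$ to $\mathbb R$. The converse in the next theorem is a computation in rank two, for which see also \cite{ac}.

\begin{theorem}\label{real}
For a real Cartan matrix $A$ the following are equivalent.
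\begin{itemize}
\item[(a)] $A$ is of Coxeter type.
\item[(b)] For every word $\ii$, reduced or not, $B_A(\ii)$ is totally sign-skew-symmetric and sign-coherent.
\end{itemize}
\end{theorem}

\begin{proof}
Assume (a). We may assume that $\ii$ is reduced. Indeed, add a letter $0$ with $a_{0j}=a_{j0}=-2$ for all $j\in S$. The new Coxeter group is the free product $W*\mathbb Z/2$, so the word $(i_1,0,i_2,0,\dots,0,i_\ell)$ is reduced. Its matrix restricts to $B_A(\ii)$ on the old positions, and mutation at old positions commutes with restriction.

Let $d$ be as in Lemma \ref{action}. Then $d(B(\T_{\ii}))=B_A(\ii)$. On $R_+\cup-R_+$ the map $d$ preserves signs, so it commutes with mutation. By Theorem \ref{main}, every matrix in the mutation class is of the form $d(B(\T))$ with $\T$ free. It is sign-skew-symmetric, since at most one of $F_{pq}$ and $F_{qp}$ is nonzero, and $F_{pp}=0$.

For sign-coherence, start from any $\T^0$ which is free on $X^0_1,\dots,X^0_\ell$. For $X^0_p$ non-projective choose an exact sequence $0\to X^0_p\to P\to N_p\to0$ in $\C_w$ with $P$ projective. Any finite sum of objects $V\otimes N_p$ is rigid, since it is stably a shift of an object of $\T^0$.

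Let $\T$ be free on $X_1,\dots,X_\ell$, and consider the minimal resolutions \eqref{res} of the $N_p$. They remain minimal after tensoring, by Lemma \ref{free}. Suppose that $L\otimes X_k$ occurs in the term $T_0$ for $N_p$, and $L'\otimes X_k$ in the term $T_1$ for $N_{p'}$, where $X_k$ is non-projective. Then $X_k$ occurs in both terms for $L^*\otimes N_p\oplus L'^*\otimes N_{p'}$. This is impossible, since the two terms of the minimal resolution of a rigid object have no common non-projective summand \cite[2.1]{dk}.

Write $-\ind_{\T}N_p=\sum_kc_{pk}^*[X_k]$ with $c_{pk}\in R$, where $*$ is the involution given by duals. We have shown that for $X_k$ non-projective the $c_{pk}$ all lie in $R_+$ or all in $-R_+$. For $\T=\T^0$ they form the identity matrix. The coefficient of $[L\otimes X_k]$ in $-\ind_{\T}(L'\otimes N_p)$ is the coefficient of $L'$ in $Lc_{pk}$. So by Proposition \ref{mut}(b) the $c_{pk}$ transform as additional rows of $B(\T)$. Applying $d$ gives sign-coherence.

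Conversely, suppose that $a_{ij}a_{ji}=4\cos^2\theta$ with $0<\theta<\pi/2$ and $\pi/\theta\notin\mathbb Z$. For the word $(i,j,i,j)$ the exchangeable part is $\left(\begin{smallmatrix}0&-a_{ij}\\a_{ji}&0\end{smallmatrix}\right)$. Conjugation by a positive diagonal matrix commutes with mutation, so we may take the entries to be $\pm2\cos\theta$. Mutate alternately at $1$ and $2$. As long as the columns at which we mutate are nonnegative, the $n$th mutation produces the appended column
$$(\sin(n+1)\theta,\ \sin n\theta)/\sin\theta.$$
For the first $n$ with $(n+1)\theta>\pi$, its entries have opposite signs.
\end{proof}

A sign-skew-symmetric square matrix is \emph{acyclic} if its indices can be ordered so that $b_{pq}\ge0$ for $p<q$. The following extends the theorem of \cite{huli} from integer to real matrices.

\begin{corollary}
An acyclic real sign-skew-symmetric matrix is totally sign-skew-symmetric and sign-coherent if and only if $|b_{pq}b_{qp}|\in\mathbb J$ for all $p\neq q$.
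\end{corollary}

\begin{proof}
The matrix is the exchangeable part of $B_A(1,\dots,n,1,\dots,n)$, where $a_{pq}=-|b_{pq}|$ for $p\ne q$. For the converse, apply the last paragraph of the previous proof to the principal submatrices of size two.
\end{proof}

\section{Connections to cluster algebras}\label{s3}

From now on $A$ is an arbitrary generalized Cartan matrix. By Theorem \ref{real}, each $B_A(\ii)$ defines a cluster algebra $\mathcal A(\ii)$ in the sense of \cite{fz}. We take it over $\mathbb C$, with the frozen variables inverted. An example which is not symmetrizable is
$$A=\begin{pmatrix}2&-1&-1\\-2&2&-1\\-1&-1&2\end{pmatrix}.$$

\subsection{Trees and positivity}
For integer matrices there is a second unfolding, which also controls the cluster variables. For each connected component of the diagram of $A$, take the coloured tree in which each vertex of colour $j$ has exactly $-a_{ij}$ neighbours of colour $i\ne j$. Let $\Gamma$ be the union of these trees. It is an unfolding with $d=1$.

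The group of colour preserving automorphisms of $\Gamma$ is transitive on each colour. With a bipartite orientation, the preprojective relations can be written without signs, so this group acts on $\nil\la$. Let $\ii$ be a reduced word for $w$. We call a locally finite cluster tilting subcategory of $\C_w$ \emph{equivariant} if its indecomposables can be indexed as $X_{k,x}$, with $c(x)=i_k$, so that $gX_{k,x}\simeq X_{k,gx}$ for all $g$. The classes are given by fixing $k$. Clearly $\T_{\ii}$ is equivariant.

\begin{proposition}\label{tree}
The partition of an equivariant subcategory is admissible. Exchanging a non-projective class gives an equivariant subcategory, and mutates the matrix of column sums of the blocks of $(\tilde b_{YZ})$. For $\T_{\ii}$ this matrix is $B_A(\ii)$.
\end{proposition}

\begin{proof}
By transitivity it is enough to exclude paths of length $n$ from $X_{k,x}$ to $X_{k,x'}$, first for $n=1$ and then for $n=2$. For such a path $x\ne x'$ by Corollary \ref{ordinary}.

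Choose $g$ with $gx=x'$. If the $g$-orbit of $x$ is finite, then $g$ fixes a vertex of the tree containing $x$, since it cannot invert an edge. Hence it fixes the midpoint of the path from $x$ to $x'$. It then maps the branch at this midpoint containing $x$ onto the branch containing $x'$. Replace $g$ by the involution which is $g$ on the first branch, $g^{-1}$ on the second, and the identity elsewhere.

In both cases $\langle g\rangle$ now acts freely on the orbit of $x$. For the symmetry $\Phi=g$, the map $\gamma$ is the action of $g$ on $K^n$. By Proposition \ref{trace}(a), the summands at the $X_{k,g^rx}$ form a nonzero free $\mathbb C\langle g\rangle$-module, which is a direct summand of $K^n$. So $1-\gamma$ is not surjective, and this contradicts Proposition \ref{trace}(b).

Exchange commutes with automorphisms, so it preserves equivariance. All columns of a block have the same sum, and this number respects sums, products and signs of blocks. The rest follows from Propositions \ref{mut} and \ref{cat}(c).
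\end{proof}

We deduce positivity from the skew-symmetric case. See \cite{lp} for another approach to positivity, which takes total sign-skew-symmetry as a hypothesis.

\begin{corollary}\label{pos}
For any word $\ii$, each cluster variable of $\mathcal A(\ii)$ is a Laurent polynomial with nonnegative integer coefficients in each extended cluster.
\end{corollary}

\begin{proof}
We may assume that $\ii$ is reduced, by inserting a letter as in Theorem \ref{real} and setting the new variables equal to $1$. The given extended cluster $(x_k)$ corresponds to an equivariant subcategory. Attach an independent variable to each of its indecomposables. Whenever a class is exchanged, apply the usual exchange relation at each of its vertices.

On any finite set $F$ of vertices, the resulting variables and the arrows meeting $F$ are also produced by a finite sequence of ordinary mutations. This follows by induction on the number of exchanges. Before the last exchange, apply the claim to the finite set $F'$ consisting of $F$ and its neighbours. Then mutate at the vertices of the exchanged class which lie in $F'$.

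So each variable obtained is a cluster variable of a finite quiver. It is a Laurent polynomial with nonnegative integer coefficients by \cite{ls}. Now specialize all initial variables in class $k$ to $x_k$. By Proposition \ref{tree}, the exchange relations specialize to those of $\mathcal A(\ii)$.
\end{proof}

\subsection{Unipotent cells}
Once $\mathcal A(\ii)$ is known to exist, the arguments used in the symmetrizable case \cite{gls3,glsf,sw} identify it with a coordinate ring. We include the details to show that symmetrizability is not used.

Let $G$ be the Kac-Moody group of $A$ \cite{kp,ku}. It has opposite Borel subgroups $B,B_-$ with unipotent subgroups $U,U_-$, and it is generated by the images of homomorphisms $\phi_i\colon\mathrm{SL}_2(\mathbb C)\to G$. Let $u_j$ be a highest weight vector of the fundamental module $L(\omega_j)$, and let $\Delta_j(h)$ be the coefficient of $u_j$ in $hu_j$. For a word $\ii$ put
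$$g_k=\phi_{i_k}\begin{pmatrix}z_k&-1\\1&0\end{pmatrix},\qquad g=g_1\cdots g_\ell,\qquad\mathcal O(\ii)=\mathbb C[z_1,\dots,z_\ell][\Delta_j(g)^{-1}\mid j\in S].$$

If $\ii$ is a reduced word for $w$, then $z\mapsto gB$ is an isomorphism from $\mathbb C^\ell$ to the Schubert cell $BwB/B$. By the Birkhoff decomposition, $g\in U_-B$ if and only if all $\Delta_j(g)$ are nonzero. So $\mathcal O(\ii)$ is the coordinate ring of $U_-\cap BwB$, viewed as an open subset of the Schubert cell. The Chevalley involution identifies this variety with $U^w=U\cap B_-wB_-$.

The function $\Delta_j(h)$ is unchanged when $h$ is multiplied on either side by a $g_k$ with $i_k\ne j$. We also need the following form of the determinantal identity of \cite{fzd}.

\begin{lemma}\label{minor}
If $i_p=i_q=i$, then for all $h\in G$ we have
$$\Delta_i(g_ph)\,\Delta_i(hg_q)=\Delta_i(h)\,\Delta_i(g_phg_q)+\prod_{j\ne i}\Delta_j(h)^{-a_{ji}}.$$
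\end{lemma}

\begin{proof}
Let $M(h)$ be the $2\times2$ matrix of coefficients of $h$ on the weight vectors $u_i$ and $f_iu_i$. The group $\phi_i(\mathrm{SL}_2)$ preserves their span and the sum of the other weight spaces. Multiplying $2\times2$ matrices, we obtain the formula with $\det M(h)$ as the last term.

Now $\det M(h)$ is the diagonal coefficient of $h$ at the vector $u_i\wedge f_iu_i$. The product in the lemma is the diagonal coefficient at $\bigotimes_{j\neq i}u_j^{\otimes(-a_{ji})}$. Both are highest weight vectors, and their weights agree on all coroots. Such a coefficient can be computed in the submodule generated by the vector, and then in its simple quotient. These two simple quotients are isomorphic as modules over the derived Kac-Moody algebra, so the coefficients agree.
\end{proof}

\begin{theorem}\label{cell}
Let $A$ be any generalized Cartan matrix and $\ii$ any word. Then $\mathcal O(\ii)$ is the cluster algebra $\mathcal A(\ii)$ with initial variables $\Delta_{i_k}(g_1\cdots g_k)$, and it equals the upper cluster algebra. In particular, for every $w\in W$ the ring $\mathbb C[U^w]$ is a cluster algebra with positive Laurent expansions.
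\end{theorem}

\begin{proof}
For $p\le q$ with $i_p=i_q=i$, put $D_{pq}=\Delta_i(g_p\cdots g_q)$. Then $D_{pp}=z_p$. For $p<q$ the polynomial $D_{pq}$ is linear in $z_q$, with leading coefficient $D_{pq^-}$. So $z_p$ and $z_q$ are the first and last variables which it involves, and the initial variables are algebraically independent.

Each $D_{pq}$ is irreducible, by induction on $q-p$. Otherwise it would be divisible by the irreducible polynomial $D_{pq^-}$. By Lemma \ref{minor}, $D_{pq^-}$ would then divide a nonzero polynomial not involving $z_p$, which is impossible. Thus the $D_{pq}$ are pairwise non-associate primes of $\mathbb C[z_1,\dots,z_\ell]$.

We next show that each $D_{pq}$ lies in an extended cluster. Consider a chain of intervals $Q_1\subset\dots\subset Q_\ell=[1,\ell]$ with $|Q_k|=k$. Let $j_k$ be the letter added at step $k$. Put $\epsilon_k=1$ if it is added on the right and $\epsilon_k=-1$ if it is added on the left, with $\epsilon_1$ arbitrary. Put $x_k=\Delta_{j_k}(\prod_{p\in Q_k}g_p)$.

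In the word $(j_1,\dots,j_\ell)$, write $i=j_k$, $l=k^-$ and $m_j=p(k,j)$. With matrix units $\mathsf E_{pq}$, put
$$B_k=\mathsf E_{kl}-\mathsf E_{lk}+\tfrac12\sum_{j\ne i}\bigl(a_{ji}(\mathsf E_{m_jl}-\mathsf E_{m_jk})+a_{ij}(\mathsf E_{km_j}-\mathsf E_{lm_j})\bigr).$$
Note that $B_1=0$. To the chain we attach the variables $x_k$ and the exchangeable columns of $\sum_k\epsilon_kB_k$. When all signs are positive, the sums telescope to \eqref{B}, and we have the initial seed.

Any two chains are related by changes of $\epsilon_1$ and interchanges of two opposite signs $\epsilon_k=\epsilon$ and $\epsilon_{k+1}=-\epsilon$. Such an interchange alters only $Q_k$, and there are two cases.

Suppose that $i=j_k$ and $j=j_{k+1}$ are different. Label the two positions by $r_i,r_j$ according to their letters, and the previous occurrences of these letters by $l_i,l_j$. The variables are unchanged. In either order, the two steps together contribute $\frac{\epsilon}2a_{ij}(\mathsf E_{r_ir_j}-\mathsf E_{l_il_j})$ to the rows of letter $i$ and the columns of letter $j$. The transposed block is treated in the same way, and nothing else changes. So the seed is only relabelled.

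Suppose that $j_k=j_{k+1}=i$. Then column $k$ is $-\epsilon(v_l+v_{k+1}+\sum_{j\ne i}a_{ji}v_{m_j})$, and row $k$ is $\epsilon(v_l+v_{k+1}+\sum_{j\ne i}a_{ij}v_{m_j})$. The remaining entries of $\epsilon(B_k-B_{k+1})$ are $\frac\epsilon2a_{ji}$ at $(m_j,l)$ and $(m_j,k+1)$, and $-\frac\epsilon2a_{ij}$ at the transposed places. By \eqref{FZ}, mutation at $k$ changes the sign of this contribution and nothing else. The exchange relation is Lemma \ref{minor}, with $h=\prod_{p\in Q_{k-1}}g_p$. So the interchange is a mutation.

It follows that all $D_{pq}$ lie in extended clusters. In particular $z_p\in\mathcal A(\ii)$. The frozen variables are the $\Delta_j(g)$ with $j$ occurring in $\ii$, and the other $\Delta_j(g)$ equal $1$. So $\mathcal O(\ii)\subseteq\mathcal A(\ii)$. By Corollary \ref{pos}, $\mathcal A(\ii)$ is contained in the upper cluster algebra.

Finally consider the two chains with constant sign. The exchangeable variables of the first are the $D_{pq}$ where $p$ is the first occurrence of its letter and $q$ is not the last. Those of the second have $q$ the last occurrence and $p$ not the first. These are disjoint sets of primes in the factorial ring $\mathcal O(\ii)$. An element which is a Laurent polynomial in both extended clusters therefore lies in $\mathcal O(\ii)$. Hence the upper cluster algebra is contained in $\mathcal O(\ii)$, and the three rings coincide.
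\end{proof}

\begin{thebibliography}{GLS4}
\bibitem[AC]{ac} R. Akagi, Z. Chen, \emph{Real $C$-, $G$-structures and sign-coherence of cluster algebras}, preprint (2025).
\bibitem[BK]{bk} B. Bakalov, A. Kirillov, \emph{Lectures on tensor categories and modular functors}, Amer. Math. Soc., 2001.
\bibitem[BY]{by} H. Bao, J. Y. Ye, \emph{Upper cluster structure on Kac-Moody Richardson varieties}, arXiv:2506.10382.
\bibitem[BFZ]{bfz} A. Berenstein, S. Fomin, A. Zelevinsky, \emph{Cluster algebras III: Upper bounds and double Bruhat cells}, Duke Math. J. 126 (2005).
\bibitem[BB]{bb} A. Bj\"orner, F. Brenti, \emph{Combinatorics of Coxeter groups}, Springer, 2005.
\bibitem[BIRS]{birs} A. B. Buan, O. Iyama, I. Reiten, J. Scott, \emph{Cluster structures for 2-Calabi-Yau categories and unipotent groups}, Compos. Math. 145 (2009); arXiv:math/0701557.
\bibitem[DK]{dk} R. Dehy, B. Keller, \emph{On the combinatorics of rigid objects in 2-Calabi-Yau categories}, Int. Math. Res. Not. (2008).
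\bibitem[De]{de} L. Demonet, \emph{Categorification of skew-symmetrizable cluster algebras}, Algebr. Represent. Theory 14 (2011).
\bibitem[DT1]{dt1} D. D. Duffield, P. Tumarkin, \emph{Categorifications of non-integer quivers: types $H_4$, $H_3$ and $I_2(2n+1)$}, arXiv:2204.12752.
\bibitem[DT2]{dt2} D. D. Duffield, P. Tumarkin, \emph{Categorifications of non-integer quivers: type $I_2(2n)$}, arXiv:2302.06988.
\bibitem[FZ1]{fzd} S. Fomin, A. Zelevinsky, \emph{Double Bruhat cells and total positivity}, J. Amer. Math. Soc. 12 (1999).
\bibitem[FZ2]{fz} S. Fomin, A. Zelevinsky, \emph{Cluster algebras I: Foundations}, J. Amer. Math. Soc. 15 (2002).
\bibitem[GLS1]{gls1} C. Geiss, B. Leclerc, J. Schr\"oer, \emph{Rigid modules over preprojective algebras}, Invent. Math. 165 (2006).
\bibitem[GLS2]{gls2} C. Geiss, B. Leclerc, J. Schr\"oer, \emph{Semicanonical bases and preprojective algebras II: A multiplication formula}, Compos. Math. 143 (2007).
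\bibitem[GLS3]{gls3} C. Geiss, B. Leclerc, J. Schr\"oer, \emph{Kac-Moody groups and cluster algebras}, Adv. Math. 228 (2011).
\bibitem[GLS4]{glsf} C. Geiss, B. Leclerc, J. Schr\"oer, \emph{Factorial cluster algebras}, Doc. Math. 18 (2013).
\bibitem[GY]{gy} K. R. Goodearl, M. T. Yakimov, \emph{Integral quantum cluster structures}, Duke Math. J. 170 (2021).
\bibitem[He]{he} E. Heng, \emph{Coxeter quiver representations in fusion categories and Gabriel's theorem}, arXiv:2302.01866.
\bibitem[HeL]{hl} E. Heng, A. M. Licata, \emph{Stability conditions and Artin-Tits groups}, arXiv:2412.15919.
\bibitem[HuL]{huli} M. Huang, F. Li, \emph{Unfolding of sign-skew-symmetric cluster algebras and its applications to positivity and $F$-polynomials}, Adv. Math. 340 (2018).
\bibitem[Ig]{ig} K. Igusa, \emph{Notes on the no loops conjecture}, J. Pure Appl. Algebra 69 (1990).
\bibitem[IY]{iy} O. Iyama, Y. Yoshino, \emph{Mutation in triangulated categories and rigid Cohen-Macaulay modules}, Invent. Math. 172 (2008).
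\bibitem[KP]{kp} V. G. Kac, D. H. Peterson, \emph{Defining relations of certain infinite dimensional groups}, Ast\'erisque, hors s\'erie (1985).
\bibitem[Ku]{ku} S. Kumar, \emph{Kac-Moody groups, their flag varieties and representation theory}, Birkh\"auser, 2002.
\bibitem[LS]{ls} K. Lee, R. Schiffler, \emph{Positivity for cluster algebras}, Ann. of Math. 182 (2015).
\bibitem[Le]{le} H. Lenzing, \emph{Nilpotente Elemente in Ringen von endlicher globaler Dimension}, Math. Z. 108 (1969).
\bibitem[LP]{lp} F. Li, J. Pan, \emph{Recurrence formula, positivity and polytope basis in cluster algebras via Newton polytopes}, preprint (2022).
\bibitem[Lu]{lu} G. Lusztig, \emph{Some examples of square integrable representations of semisimple $p$-adic groups}, Trans. Amer. Math. Soc. 277 (1983).
\bibitem[Pa]{pa} Y. Palu, \emph{Grothendieck group and generalized mutation rule for 2-Calabi-Yau triangulated categories}, J. Pure Appl. Algebra 213 (2009).
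\bibitem[QZ]{qz} Y. Qiu, X. Zhang, \emph{Fusion-stable structures on triangulated categories}, arXiv:2310.02917.
\bibitem[SW]{sw} L. Shen, D. Weng, \emph{Cluster structures on double Bott-Samelson cells}, Forum Math. Sigma 9 (2021).
\end{thebibliography}

\end{document}
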